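\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate,hyperref}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Oish}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\MSF}{\mathrm{MSF}}

\title{Optimal Vertex Fault-Tolerant Spanners in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bodwin, Dinitz and Robelle [SODA '21] showed that a $(2k-1)$-spanner that tolerates $f$ vertex faults and has the optimal number $O(f^{1-1/k}n^{1+1/k})$ of edges can be computed in time $\Oish(f^{1-1/k}n^{2+1/k}+mf^2)$. They asked whether $\Oish(m)$ time is enough. Parter [STOC '22] reached this running time, but with polylogarithmically many times too many edges. We answer the question in full: we give a randomized algorithm that, for every weighted graph and all $f$ and $k$, computes such a spanner with $O(f^{1-1/k}n^{1+1/k})$ edges in $\Oish(m)$ time. The result appears to be new even without faults, where earlier near-linear time algorithms for weighted graphs lose either a factor of $k$ in the size or a factor of $1+\eps$ in the stretch.
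\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices, $m$ edges and edge weights $w$. A subgraph $H$ is a \emph{$t$-spanner} of $G$ if $d_H(u,v)\le t\cdot d_G(u,v)$ for every two vertices $u,v$~\cite{PS89}; the number $t$ is the \emph{stretch}. The greedy algorithm of Alth\"ofer et al.~\cite{ADDJS93} finds a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges, which is best possible under the Erd\H{o}s girth conjecture.

For unweighted graphs, Halperin and Zwick~\cite{HZ96} attain this tradeoff in linear time. With weights, the fast algorithms all give something up. Baswana and Sen~\cite{BS07} use $O(kn^{1+1/k})$ edges. Le and Solomon~\cite{LS22}, improving on~\cite{MPVX15,EN19}, have stretch $(2k-1)(1+\eps)$ and $O(\eps^{-1}\log(1/\eps)\,n^{1+1/k})$ edges. The fastest algorithm we know of that gives up nothing is due to Roditty and Zwick~\cite{RZ11}, and takes $O(kn^{2+1/k})$ time.

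\subsection{Fault Tolerance}

We study spanners that remain spanners after some vertices are deleted.

\begin{definition}
A subgraph $H\subseteq G$ is an \emph{$f$-vertex fault-tolerant ($f$-VFT) $t$-spanner} if $H\setminus F$ is a $t$-spanner of $G\setminus F$ for every set $F$ of at most $f$ vertices.
\end{definition}

The first constructions for general graphs are due to Chechik, Langberg, Peleg and Roditty~\cite{CLPR10}, and Dinitz and Krauthgamer~\cite{DK11} made the dependence on $f$ polynomial. The correct size for stretch $2k-1$ is $\Theta(f^{1-1/k}n^{1+1/k})$. The lower bound, which assumes the girth conjecture, is from~\cite{BDPW18}, and the upper bound was proved for fixed $k$ in~\cite{BDPW18} and for all $k$ in~\cite{BP19}. Both upper bounds analyze an exponential-time greedy algorithm.

Attention then moved to running time (see Table~\ref{tab:prior}). Dinitz and Robelle~\cite{DR20} obtained polynomial time with $k$ times too many edges. Bodwin, Dinitz and Robelle~\cite{BDR21} obtained optimal size in time $\Oish(f^{1-1/k}n^{2+1/k}+mf^2)$, and asked for optimal size in time $\Oish(m)$. Parter~\cite{Par22} came within polylogarithmic factors of optimal size in that time, using a fault-tolerant version of the Baswana--Sen algorithm that was later simplified in~\cite{PPST25}. She left the removal of these factors open, and pointed out that the Baswana--Sen algorithm is already suboptimal when there are no faults.

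\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llcl}
\toprule
\textbf{Spanner Size} & \textbf{Runtime} & \textbf{Optimal Size?} & \textbf{Citation}\\
\midrule
$O(f^{1-1/k}n^{1+1/k})$ & $mn^{O(f)}$ & \checkmark & \cite{BP19}\\
$O(kf^{1-1/k}n^{1+1/k})$ & $\Oish(f^{2-1/k}mn^{1+1/k})$ & & \cite{DR20}\\
$O(f^{1-1/k}n^{1+1/k})$ & $\Oish(f^{1-1/k}n^{2+1/k}+mf^2)$ & \checkmark & \cite{BDR21}\\
$\Oish(f^{1-1/k}n^{1+1/k})$ & $\Oish(m)$ & & \cite{Par22}\\
$O(f^{1-1/k}n^{1+1/k})$ & $\Oish(m)$ & \checkmark & \textbf{(this paper)}\\
\bottomrule
\end{tabular}
\caption{Algorithms for $f$-VFT $(2k-1)$-spanners of weighted graphs with optimal or nearly optimal size. The notation $\Oish$ hides factors polylogarithmic in $n$.}
\label{tab:prior}
\end{table}

\subsection{Our Results and Techniques}

We show that optimal size and near-linear time can be had together.

\begin{theorem}\label{thm:main}
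There is a randomized algorithm that takes a weighted graph and integers $f,k\ge1$, runs in $\Oish(m)$ time, and with high probability outputs an $f$-VFT $(2k-1)$-spanner with $O(f^{1-1/k}n^{1+1/k})$ edges. The hidden constants are absolute.
\end{theorem}

There is no restriction on $f$, on $k$, or on the range of the weights. Taking $f=1$ gives the following consequence for ordinary spanners.

\begin{corollary}
A $(2k-1)$-spanner of a weighted graph with $O(n^{1+1/k})$ edges can be computed with high probability in $\Oish(m)$ time.
\end{corollary}

\paragraph{Limitations.} Two features of~\cite{BDR21} do not carry over. We have no deterministic version of our algorithm. Also, ``optimal'' here means matching the lower bound of~\cite{BDPW18}, whereas the greedy algorithms would remain optimal even if the girth conjecture were false. Our constants are very large, and we have not tried to reduce them.

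\subsubsection{Fault Tolerance by Voting}

We color the vertices at random with $\Theta(f)$ colors. For each color we build a subgraph with $O(n(n/f)^{1/k})$ edges, in which we try to join the endpoints of each edge by a short path whose interior has that color. An edge served by more than $f$ colors can be dropped, since $f$ faults cannot hit all of these colors. We add every other edge to the spanner. There are few such edges, because each color fails to serve only $O(fn(n/f)^{1/k})$ edges. The work for a color involves only the edges that touch it, so the total time does not grow with $f$.

Sampling vertices at rate about $1/f$ goes back to~\cite{DK11}. Deciding on an edge by a vote among sampled subgraphs is the main idea of~\cite{BDR21}, and a vote that may also postpone an edge appears in~\cite{PPST25}. In contrast to~\cite{BDR21}, our voters are built directly from the input, and none of them has to be updated when the spanner grows.

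To serve the edges with one color we carve out balls of geometrically distributed radius, as in Linial and Saks~\cite{LS93} and Bartal~\cite{Bar96}; see~\cite{MPVX15,EN19} for related spanner constructions. We count unserved edges by arguments modeled on the sampling lemma of Karger, Klein and Tarjan~\cite{KKT95}. This already settles the unweighted case (Sections~\ref{sec:voting} and~\ref{sec:carving}).

\subsubsection{Handling Weights}

We split the edges into classes of nearly equal weight. Two difficulties arise, and both are present without faults.

First, treating a class as unweighted gives stretch slightly above $2k-1$. The excess arises only in balls of the largest radius. In Section~\ref{sec:oneclass} we replace these balls by exact shortest-path trees from a few random centers. We then carve the rest of the class in decreasing order of distance from these centers, and show that in this order smaller radii suffice.

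Second, a vertex pays once for each class in which it has an edge. In Section~\ref{sec:narrow} we reduce the number of such classes to a constant. If there are $2^\ell$ classes per vertex, we carve all of them with a budget that is $4^\ell$ times too small. Some balls then grow too large, but their centers come from one small set $A$ shared by all classes. This lets us serve every edge at a vertex $v$ except those of weight very close to $d(v,A)/k$, and these lie in only $O(\ell)$ classes. Repeating the step gives a geometric series of costs. To start the process we contract pieces of a minimum spanning forest, following the clustering idea of Le and Solomon~\cite{LS22}.

\section{Preliminaries and Notation}\label{sec:prelim}

The input graph is simple and has no isolated vertices. Weights are positive.\footnote{Edges of weight zero can be treated separately, as an unweighted graph.} Arithmetic on weights (including rounding a quotient) and sampling from elementary distributions take $\Oish(1)$ time. Logarithms are in base $2$, and ``with high probability'' means with probability at least $1-1/n$. Put
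\[
N=n/f,\qquad \lambda=N^{1/k},\qquad L=\log\lambda ,
\]
so that the target size is $O(fn\lambda)$. These parameters, and the notation $\Oish$, always refer to the input graph, even when we work on a subgraph.

We may assume that
\begin{equation}\label{eq:normal}
k\ge2,\qquad L\ge1000,\qquad m\ge fn .
\end{equation}
Indeed, if $k=1$, $N<2^{2000}$ or $m<fn$, then $G$ itself has $O(fn\lambda)$ edges. Otherwise, if $L<1000$, we decrease $k$ to $\lfloor(\log N)/1000\rfloor$. After this $1000\le L\le2000$, so the target size is $O(fn)$. Note that~\eqref{eq:normal} implies $k\le\log n$.

We say that $H$ \emph{protects} an edge $uv$ if $d_{H\setminus F}(u,v)\le(2k-1)w(uv)$ for all $F\subseteq V\setminus\{u,v\}$ with $|F|\le f$. A subgraph that protects every edge is an $f$-VFT $(2k-1)$-spanner, as one sees by replacing each edge of a shortest path of $G\setminus F$. So we may protect different sets of edges separately and take the union.

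We use two standard tail bounds for a sum $X$ of $s$ independent indicator variables: $\Pr[X\ge\E X+s/8]\le e^{-s/32}$, and $\Pr[X>y]\le2^{-y}$ for $y>2e\,\E X$.

\section{Fault Tolerance by Voting}\label{sec:voting}

\subsection{Trials}

Let $G'$ be a subgraph of $G$ with $n'$ vertices and $m'$ edges. Fix a positive integer $b=\Oish(1)$, and put $q=8bf$ and $p=1/q$. A \emph{sample} is a set containing each vertex of $G'$ independently with probability $p$. Its expected size is at most $pn\le N/8$.

\begin{definition}
A \emph{trial} on $G'$ is a randomized algorithm that receives $b$ independent samples, whose members are called \emph{active}. It \emph{keeps} some edges of $G'$, and gives each edge one of four labels: \emph{spanned}, \emph{missed}, \emph{deferred} or \emph{crowded}. If $uv$ is labeled spanned, the kept edges must contain a $u$--$v$ walk of length at most $(2k-1)w(uv)$ whose vertices other than $u,v$ are active. The \emph{cost} of the trial is
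\[
\E[\text{number of kept edges}]+p\cdot\E[\text{number of missed edges}].
\]
The trial is \emph{fast} if, given the list of the $m^*$ edges with an active endpoint, it takes $\Oish(m^*+n')$ time to produce the kept edges and a data structure that returns the label of any edge in $\Oish(1)$ time.
\end{definition}

The labels deferred and crowded mark edges to be handled later. They are used only in Section~\ref{sec:narrow}.

\begin{algorithm}[ht]
\caption{Voting}\label{alg:vote}
\begin{algorithmic}[1]
\STATE Choose independent uniformly random colorings $\chi_1,\dots,\chi_b:V(G')\to\{1,\dots,q\}$
\FOR{$j=1$ \TO $q$}
\STATE Run the trial with the samples $\chi_1^{-1}(j),\dots,\chi_b^{-1}(j)$
\ENDFOR
\FORALL{edges $e$ of $G'$}
\STATE Look up the label of $e$ in $\lceil300\ln n\rceil$ independently chosen random runs
\STATE Let the \emph{verdict} on $e$ be a most frequent label among these
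\ENDFOR
\RETURN the verdicts, and the graph $H'$ of all edges kept by some run or with verdict missed
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:vote}
For a fast trial of cost $\kappa$, Algorithm~\ref{alg:vote} takes $\Oish(m'+fn')$ time, and $\E|E(H')|\le8q\kappa+1$. With probability at least $1-n^{-5}$, the verdict on every edge agrees with more than $q/8$ runs, and $H'$ protects every edge with verdict spanned or missed.
\end{lemma}

\begin{proof}
A verdict receives at least a quarter of the lookups. A label given by at most $q/8$ runs does so with probability at most $n^{-9}$. By a union bound over edges and labels, with probability at least $1-n^{-5}$ all verdicts agree with more than $q/8=bf$ runs. Suppose this happens.

Each vertex is active in at most $b$ runs. So if $uv$ has verdict spanned and $F\subseteq V\setminus\{u,v\}$ has size at most $f$, some run labels $uv$ spanned and has no active vertex in $F$. The walk of that run avoids $F$. Edges with verdict missed belong to $H'$, and their number is at most $8/q$ times the total number of misses over all runs. Each run on its own has the distribution of the trial, so linearity of expectation gives the size bound. The failure event contributes at most $1$.

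Each edge has an active endpoint in at most $2b$ runs. Hence the runs take $\Oish(bm'+qn')$ time in total, and the lookups take $\Oish(m')$.
\end{proof}

A \emph{route} from $x$ to $v$ is a walk of kept edges whose vertices other than $v$ are active. The trivial walk is a route from $v$ to itself. We will usually certify that $uv$ is spanned by routes from a common vertex to $u$ and to $v$.

\subsection{A First Algorithm}

We begin by turning the Baswana--Sen algorithm~\cite{BS07} into a trial. Its basic step is a \emph{scan}. A vertex $v$ has a list of some of its edges $vu$, sorted by weight, each with a \emph{tag}. It also has a sample $S$, independent of the list and the tags. Going through the list, $v$ \emph{examines} $vu$ if it has not yet kept an edge with the same tag in this scan, and it keeps an examined edge $vu$ if $u\in S$. The scan may be told to stop upon keeping an edge whose tag lies in a set that is independent of $S$. Whether $vu$ is examined does not depend on whether $u\in S$, so
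\begin{equation}\label{eq:scan}
p\cdot\E[\text{number of examined edges}]=\E[\text{number of kept edges}].
\end{equation}
An edge $e$ of the list is \emph{matched} if the scan keeps an edge with the same tag and weight at most $w(e)$. Every edge that the scan reaches is matched or examined. To find the kept edges it is enough to read the entries with $u\in S$.

\begin{theorem}\label{thm:first}
In $\Oish(m'+fn')$ time one can compute a subgraph of $G'$ with $O(k^2fn'\lambda)$ edges in expectation that protects all edges of $G'$ with probability at least $1-n^{-5}$.
\end{theorem}

\begin{proof}
We give a fast trial with $b=k$ samples $S_1,\dots,S_k$ and cost at most $2k\lambda n'$, and apply Lemma~\ref{lem:vote}. Let $C_0=V(G')$ and $C_k=\emptyset$. For $0<i<k$, let $C_i$ contain each vertex of $C_{i-1}$ independently with probability $1/\lambda$. Put $c_0(v)=v$ and $\theta_0(v)=0$.

In phase $i=1,\dots,k$, each vertex $v$ scans its edges $vu$ with $w(vu)\ge\theta_{i-1}(u)$, using the tags $c_{i-1}(u)$ and the sample $S_i$. It stops when it keeps an edge $vu$ with tag in $C_i$, and then sets $c_i(v)=c_{i-1}(u)$ and $\theta_i(v)=w(vu)$. If this never happens, $\theta_i(v)=\infty$. An edge is labeled spanned if it is matched in some scan, and missed otherwise. This takes $2k$ dictionary lookups to decide, so the trial is fast.

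By induction, if $\theta_i(v)<\infty$ there is a route from $c_i(v)$ to $v$ of length at most $i\theta_i(v)$. So if $e=vu$ is matched in the scan of $v$ in phase $i$, there are routes from its tag to $u$ and to $v$ of lengths at most $(i-1)w(e)$ and $iw(e)$. Thus the labels are valid.

Let $e=uv$ be missed, and let $i\ge1$ be least with $\max\{\theta_i(u),\theta_i(v)\}>w(e)$; it exists because $\theta_k=\infty$. Say $\theta_i(v)>w(e)$. Then $e$ is on the list of $v$ in phase $i$ and the scan reaches it, so $e$ is examined. By~\eqref{eq:scan} it remains to show that each scan keeps at most $\lambda$ edges in expectation. For $i<k$ this holds because the kept edges have distinct tags, each of which stops the scan with probability $1/\lambda$. For $i=k$ all tags lie in $S_1\cap C_{k-1}$, which has expected size at most $N\lambda^{1-k}=\lambda$.
\end{proof}

This proves Theorem~\ref{thm:main} for bounded $k$. The rest of the paper removes the factor $k^2$.

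\section{Carving Balls Through a Sample}\label{sec:carving}

We now describe our main subroutine. It can treat certain sets of nearby vertices as single nodes, a feature that is needed only in Section~\ref{sec:narrow}.

\begin{definition}
A \emph{piece} is a subgraph $P$ together with a partition of its vertices into a \emph{root} $X_0$ (possibly empty), some \emph{groups}, and \emph{loose} vertices. Its \emph{load} is
\[
\omega(P)=(\text{number of loose vertices})+(\text{number of groups})/p .
\]
The piece is \emph{plain} if all its vertices are loose.
\end{definition}

Algorithm~\ref{alg:carve} takes a piece $P$, a sequence of disjoint \emph{seeds} $X_1,X_2,\ldots\subseteq V(P)\setminus X_0$, a \emph{growth rate} $\mu\ge1$ and an integer \emph{cap} $r\ge0$. Its randomness consists of two samples $\In,\Out$ and \emph{radii} $\rho_1,\rho_2,\ldots\in\{0,\dots,r\}$, all independent, with $\Pr[\rho_i\ge h]=\mu^{-h}$ for $0\le h\le r$. The root acts as a seed with $\rho_0=0$. Vertices and edges are processed in a fixed order.

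\begin{algorithm}[ht]
\caption{Carving}\label{alg:carve}
\begin{algorithmic}[1]
\STATE Declare all vertices \emph{free}
\FOR{$i=0,1,2,\dots$}
\STATE $B_i\leftarrow X_i$
\FOR{$h=0$ \TO $\rho_i$}
\STATE Let $Y$ be the set of free vertices in $B_i$; ball $i$ \emph{captures} them, and they stop being free
\FORALL{$u\in Y$, and for each such $u$ all edges $uv$ of $P$}
\IF{$v$ is free, $v\notin B_i$, and $u$ is not tied to a group containing $v$}\label{line:test}
\STATE \textbf{if} $u\in\Out$ \textbf{then} keep $uv$ and add $v$ to $B_i$
\IF{$v\in\In$ and $v$ lies in a group $Q$}
\STATE Keep $uv$ and \emph{tie} $u$ to $Q$
\STATE \textbf{if} $u\in\Out$ \textbf{then} add all of $Q$ to $B_i$
\ENDIF
\ENDIF
\ENDFOR
\ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

We call one iteration of the loop over $h$ a \emph{step}. The ordered pair $(u,v)$ is \emph{examined} if it passes the test in line~\ref{line:test}. An edge is \emph{covered by ball $i$} if ball $i$ captures one endpoint and the final set $B_i$ contains the other. It is \emph{covered by a tie} if one endpoint is tied to the group of the other. It is \emph{lost} if it has an endpoint in some $X_i$, $i\ge0$, and is not covered in either way.

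\begin{lemma}\label{lem:routes}
Let $a>0$ and $\eps\ge0$, and put $\gamma=1+5\eps$. Suppose that all edges of $P$ have weight at most $(1+\eps)a$. Suppose also that, before the carving, each group has a \emph{hub} with a route of length at most $2\eps a$ to each of its members, and each $X_i$ has a hub $x_i$ with a route of length at most $d_i$ to each of its members. Then:
\begin{enumerate}[(a)]
\item There is a route from $x_i$ to each vertex of $B_i$ of length at most $d_i+(\rho_i+1)\gamma a$.
\item The endpoints of an edge covered by ball $i$ are joined by a kept walk of length at most $2d_i+(2\rho_i+1)\gamma a$ whose other vertices are active. For an edge covered by a tie, the same holds with length $\gamma a$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u$ is tied to $Q$ by the edge $uv$, then $v$ is active. So $u$ reaches every member of $Q$ through $v$ and the hub of $Q$, by a walk of length at most $(1+\eps)a+4\eps a=\gamma a$ through active vertices. This proves the claim on ties. Balls grow only from vertices of $\Out$, which are active. By induction, a vertex that enters $B_i$ in step $h$ has a route from $x_i$ of length at most $d_i+(h+1)\gamma a$, which gives (a). A vertex captured by ball $i$ belongs to $B_i$ before step $\rho_i$, so its route has length at most $d_i+\rho_i\gamma a$. This gives (b).
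\end{proof}

The \emph{cost} of a carving is $\E[\text{number of kept edges}]+p\cdot\E[\text{number of lost edges}]$.

\begin{lemma}\label{lem:carvecost}
Let $z$ be the expected number of seeds $X_i$, $i\ge1$, that meet $\Out$.
\begin{enumerate}[(a)]
\item The cost of the carving is at most $3(\mu+1+z\mu^{-r})\,\omega(P)$.
\item If $P$ is plain, the cost is at most $3(\mu|V(P)|+\E J)$, where $J$ is the number of times a vertex is added to a ball in a step with $h=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the expected number of examined pairs. Consider a lost edge $uv$. Every vertex of every $X_i$ is eventually captured, so we may let $u$ be an endpoint that is captured first, say by ball $i$. Since the edge is not covered, $v\notin B_i$ and $u$ is never tied to the group of $v$. In particular $v$ is still free when $u$ is processed, and $(u,v)$ is examined. So the expected number of lost edges is at most $Z$.

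We claim that, with all other randomness fixed, whether $(u,v)$ is examined depends neither on whether $u\in\Out$ nor on whether $v\in\In$.

Membership of $u$ in $\Out$ is first used when the edges of $u$ are processed. During that time it can add to $B_i$ only the endpoints of earlier edges of $u$ and groups to which $u$ is tied. Neither changes the test for a later edge of $u$.

Membership of $v$ in $\In$ is used only when some pair $(u',v)$ is examined, say by ball $i$. If $u'\notin\Out$, it affects only the treatment of the other edges of $u'$, and these change no ball. If $u'\in\Out$, then $v$ enters $B_i$ either way, so ball $i$ examines no further pair ending at $v$. If ball $i$ takes another step, it captures $v$, and no pair ending at $v$ is ever examined again. If it does not, the set of free vertices at the start of ball $i+1$ is unaffected, and later balls depend on the past only through this set. This proves the claim.

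Thus an examined pair $(u,v)$ has $u\in\Out$ and $v\in\In$ independently with probability $p$ each. The expected number of kept edges is therefore at most $2pZ$, and the cost is at most $3pZ$. Moreover,
\[
Z=\frac1p\,\E[\text{number of additions of loose vertices}]+\frac1{p^2}\,\E[\text{number of additions of whole groups}].
\]

Fix a loose vertex or a group. It is added at most once per step. Suppose it is added in a step with $i\ge1$ and $h<r$. Given the history, ball $i$ takes another step with probability $1/\mu$. In that case none of its vertices remains free, and it is never added again. So the expected number of such additions is at most $\mu$, which proves (b). The remaining additions occur in the single step of ball $0$, or in the last step of a ball with $\rho_i=r$. A ball whose seed avoids $\Out$ adds nothing. So there are at most $1+z\mu^{-r}$ remaining additions in expectation, which proves (a).
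\end{proof}

\begin{lemma}\label{lem:carvetime}
Suppose we are given the set $E^*$ of edges of $P$ with an endpoint in $\In\cup\Out$. Suppose that for any vertex we can find in $\Oish(1)$ time its group and its seed, including the radius of that seed and a key giving its place in the order. Then the kept edges can be found in $\Oish(|E^*|)$ time. Afterwards, we can find in $\Oish(1)$ time all balls and ties that cover a given edge of $P$.
\end{lemma}

\begin{proof}
Examining an edge outside $E^*$ has no effect. So we run the algorithm on $E^*$ and the set $V^*$ of its endpoints, skipping seeds that avoid $V^*$. We record ties, captures, and the additions of vertices and groups in dictionaries. We list the members in $V^*$ of an added group only if the ball takes another step. This happens at most once per group, so the time is $\Oish(|E^*|)$.

A vertex outside $V^*$ is captured by the ball of its own seed, or by the ball that added its group and took another step, whichever comes first (if either exists). A vertex lies in $B_i$ exactly when it lies in $X_i$, or it or its group was added to $B_i$. So a query takes $O(1)$ lookups.
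\end{proof}

These lemmas already prove Theorem~\ref{thm:main} for unweighted graphs. Carve $G$ as a plain piece with singleton seeds, $\mu=\lambda$ and $r=k-1$, and label covered edges spanned and lost edges missed. The labels are valid by Lemma~\ref{lem:routes} with $\eps=0$. Since $z\le N$, the cost is $O(\lambda n)$, and Lemma~\ref{lem:vote} applies with $b=2$.

\section{Optimal Size for One Weight Class}\label{sec:oneclass}

By Theorem~\ref{thm:first} and~\eqref{eq:normal}, we may assume from now on that $M:=\min\{k,L\}\ge1000$. Put
\[
g=\lceil k/L\rceil,\qquad \eps=\frac{g}{20k}.
\]
Then $gL\ge k$ and $k/M\le g\le2k/M$, so $10M\le1/\eps\le20M$.

We sort the edges and split them into \emph{classes} $1,2,\dots$ as follows. Let $a_t$ be the least weight of an edge not in an earlier class. Class $t$ consists of the edges with weight in $[a_t,(1+\eps)a_t)$. Thus $a_{t+1}\ge(1+\eps)a_t$.

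Consider carving a piece within one class, in the setting of Lemma~\ref{lem:routes} with $a=a_t$. Call ball $i$ \emph{short} if
\begin{equation}\label{eq:short}
d_i+\rho_ia\le(k-1-g+2\eps)a .
\end{equation}
A short ball has $\rho_i\le k-1$, and hence
\[
2d_i+(2\rho_i+1)\gamma a\le\bigl(2k-1-2g+4\eps+5\eps(2k-1)\bigr)a\le(2k-1-2g+10\eps k)a\le(2k-1)a .
\]
So an edge covered by a short ball or by a tie may be labeled spanned.

\begin{lemma}\label{lem:oneclass}
If all edges of $G'$ lie in one class, there is a fast trial on $G'$ with $b=4$ and cost $O(\lambda n')$ that labels every edge spanned or missed.
\end{lemma}

\begin{proof}
Let the weights lie in $[a,(1+\eps)a)$.

Suppose first that $k>L$. Carve $G'$ as a plain piece with singleton seeds, each its own hub, with $r=k-1-g$ and $\mu=N^{1/(k-g)}$. All balls are short, so we label covered edges spanned and lost edges missed. We have $z\mu^{-r}\le N\mu^{-r}=\mu$. Also $\log\mu=L+gL/(k-g)\le L+4$, because $gL\le2k$ and $g\le k/2$. Lemmas~\ref{lem:carvecost} and~\ref{lem:carvetime} finish this case.

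Now suppose that $k\le L$, so that $g=1$ and $\eps=1/(20k)$. Name the samples $S,S',\In,\Out$. The trial has three parts.
\begin{enumerate}
\item Let $A$ contain each vertex of $S$ independently with probability $\lambda/N$. Each vertex then lies in $A$ with probability $\alpha=p\lambda/N$, and $\E|A|\le\lambda$. Run Dijkstra's algorithm from $A$, but relax the edges of a settled vertex $u\notin A$ only if its distance label $D(u)$ is at most $(k-1)a$ and $u\in\Out$. Keep the resulting forest. Every $v$ with $D(v)<\infty$ now has a route of length $D(v)$ from a vertex $c(v)\in A$.
\item Each vertex $v$ scans its edges $vu$ with $D(u)\le(k-1)w(vu)$, using the tags $c(u)$ and the sample $S'$, without stopping.
\item Let $P$ be the plain piece on $\{v:D(v)>(k-1)a\}$ formed by the edges that are on no list, that is, those with
\begin{equation}\label{eq:rest}
(k-1)w(uv)<\min\{D(u),D(v)\}.
\end{equation}
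Carve $P$ with $\mu=\lambda$, $r=k-2$, and singleton seeds \emph{in nonincreasing order of $D$}. The radii are drawn in advance, one for each vertex of $G'$.
\end{enumerate}
An edge is labeled spanned if it is matched in part 2 or covered in part 3, and missed otherwise.

\emph{Correctness.} If $e=vu$ is matched in the scan of $v$, there are routes from $c(u)$ to $u$ and to $v$ of lengths at most $(k-1)w(e)$ and $kw(e)$. All balls in part 3 are short.

\emph{Cost.} Part 1 keeps at most $n'$ edges. Each scan keeps at most $|A|$ edges, so by~\eqref{eq:scan} part 2 and its unmatched edges cost at most $2\lambda n'$. Part 1 tests membership in $\Out$ only for vertices outside $P$. So, conditioned on the execution of part 1, the set $\Out\cap V(P)$ is still a sample of $V(P)$, and Lemma~\ref{lem:carvecost}(b) applies. After averaging over part 1, it remains to show that the unconditional expectation of $J$ is at most $\lambda n'$.

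Let $\delta(x,y)$ be the least length of an $x$--$y$ walk in $G'$ with at most $k-1$ edges and all interior vertices in $\Out$, or $\infty$ if there is none. On such a walk starting in $A$, every interior vertex is within length $(k-2)(1+\eps)a\le(k-1)a$ of the start. By induction along the walk, part 1 relaxes the edges of each of these vertices. Hence $D(x)\le\delta(x,A)$ for every $x$.

Suppose that the ball with seed $\{x\}$ adds $y$ in step $h=k-2$. Then $x\in\Out$, the radius of $x$ is $k-2$, and $P$ has an $x$--$y$ path with $k-1$ edges and interior in $\Out$. All vertices of this path were free when the ball started. They are not earlier seeds, so their $D$-values are at most $D(x)$. By~\eqref{eq:rest}, each edge of the path has weight less than $D(x)/(k-1)$. Therefore
\[
\delta(x,y)<D(x)\le\delta(x,A).
\]
We count such $y$ as in the analysis of bunches by Thorup and Zwick~\cite{TZ05}. Fix $\Out$ and the radii, and sort the vertices by $\delta(x,\cdot)$. The set $A$ is independent of this order, so the expected number of vertices that precede all members of $A$ is at most $1/\alpha$. Summing over $x$,
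\[
\E J\le n'\cdot p\cdot\lambda^{-(k-2)}/\alpha=n'N\lambda^{1-k}=\lambda n' .
\]

\emph{Running time.} Parts 1 and 2 read only edges with an active endpoint. The values $D$ tell us which lists contain a given edge, and Lemma~\ref{lem:carvetime} handles part 3.
\end{proof}

\section{Optimal Size for Arbitrary Weights}\label{sec:narrow}

Lemma~\ref{lem:oneclass} suffices if every vertex has edges in $O(1)$ classes. We now reduce to that case. The trials in this section use $b=5$ samples, named $S_0,\In,\Out,\In',\Out'$.

\subsection{Reducing the Number of Classes}

\begin{definition}
A \emph{layout} consists of a set of kept edges, a set $R\subseteq S_0$ with $|R|\le N$, and a family of edge-disjoint pieces, each within one class. In a piece of class $t$, each group and the root (if nonempty) must have a hub in $R$, with a route through $S_0$ of length at most $2\eps a_t$ to each member. Within a piece, these hubs must be distinct from each other and from the loose vertices. The \emph{load} $\omega$ of the layout is the total load of its pieces.
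\end{definition}

A layout may depend on $S_0$ and on its own random choices, but not on the other samples. The simplest example is the \emph{plain layout}. It has no kept edges, $R=\emptyset$, and one plain piece for each class, on the endpoints of the edges of that class.

Fix a layout and an integer $\ell$ with $1\le\ell\le M/28$. Put $\mu=\lambda/4^\ell$ and $r_1=k+4g\ell$. Then $7g\ell\le k/2$ and $L-2\ell\ge L/2$. Consequently $r_1(L-2\ell)\ge kL-2k\ell+2g\ell L\ge kL$, that is,
\begin{equation}\label{eq:r1}
\mu^{r_1}\ge N .
\end{equation}
The \emph{narrowing trial} works as follows. In each piece, $a$ stands for the value $a_t$ of its class, and seeds are ordered by the names of their hubs.
\begin{enumerate}
\item For every vertex $x$, draw a radius $\rho(x)$ with growth rate $\mu$ and cap $r_1$. Carve each piece using $\In$ and $\Out$. The seeds are the groups and the loose vertices, each loose vertex being its own hub. A seed with hub $x$ has radius $\rho(x)$, \emph{the same in every piece}. (The root has radius $0$ as always.)
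\item Let $A=\{x\in R\cup\Out:\rho(x)\ge k-g\}$. For every vertex $v$, let $D(v)$ be the length of a shortest route from $A$ to $v$ that uses the edges kept so far and passes only through $S_0\cup\In\cup\Out$. Let $c(v)\in A$ be its first vertex. If there is no such route, $D(v)=\infty$.
\item Carve each piece again, using $\In'$ and $\Out'$. For each $x\in A$ there is a seed with hub $x$, consisting of the vertices $v$ of the piece, outside the root, with $c(v)=x$ and $D(v)\le(k-7g\ell)a$. Each $x\in A$ gets a new radius with growth rate $\mu$ and cap $r_2=5g\ell$.
\item Label an edge of a piece \emph{spanned} if it is covered in part 1 by a tie or by a ball of radius at most $k-1-g$, or if it is covered in part 3. Otherwise, label it \emph{deferred} if both of its endpoints $v$ satisfy
\begin{equation}\label{eq:window}
(k-7g\ell)a<D(v)\le(k+7g\ell)a ,
\end{equation}
and label it \emph{missed} if not.
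\end{enumerate}

\begin{lemma}\label{lem:narrowcorrect}
The labels spanned are valid, and every missed edge is lost in one of the two carvings. Each vertex is incident to deferred edges of at most $560\ell$ classes.
\end{lemma}

\begin{proof}
In part 1 we have $d_i\le2\eps a$, so balls of radius at most $k-1-g$ are short. In part 3 the ball of the root is short for the same reason, and every other ball has $d_i+\rho_ia\le(k-2g\ell)a\le(k-1-g)a$. This proves the first claim.

Let $e$ be a missed edge that is not lost in part 1. There every vertex lies in a seed or in the root, so $e$ is covered, necessarily by a ball of radius at least $k-g$. The hub of this ball lies in $A$: it is either in $R$, or it is a loose vertex whose ball grew, and so is in $\Out$. We have $r_1+1\le k+5g\ell\le3k/2$. By Lemma~\ref{lem:routes}(a), both endpoints $v$ of $e$ satisfy
\[
D(v)\le2\eps a+(r_1+1)(1+5\eps)a\le(k+5g\ell+10\eps k)a\le(k+7g\ell)a .
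\]
Since $e$ is not deferred, one endpoint has $D(v)\le(k-7g\ell)a$. In part 3 this endpoint lies in a seed or in the root. As $e$ is not covered in part 3, it is lost there.

Finally, if $v$ satisfies~\eqref{eq:window} for two classes $t<t'$, then
\[
(1+\eps)^{t'-t}\le\frac{a_{t'}}{a_t}<\frac{k+7g\ell}{k-7g\ell}\le1+\frac{28g\ell}{k}=1+560\eps\ell\le(1+\eps)^{560\ell},
\]
and so $t'-t<560\ell$.
\end{proof}

\begin{lemma}\label{lem:narrowcost}
For a fixed layout of load $\omega$, parts 1--4 have cost at most $24\lambda4^{-\ell}\omega$. They are fast provided that, for any edge, we can find in $\Oish(1)$ time its piece and the status of its endpoints in that piece (loose, in the root, or in a group with a given hub).
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:carvecost}(a) to each piece $P$ separately. Different pieces share randomness, but within a piece the hubs are distinct and so the radii are independent. In part 1, $z\le|R|+pn\le2N$, so by~\eqref{eq:r1} the cost is at most $3(\mu+3)\omega(P)$. In part 3 we condition on parts 1 and 2, which are independent of $\In'$, $\Out'$ and the new radii. Here $z\le|A|$, and by~\eqref{eq:r1},
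\[
\E|A|\le2N\mu^{-(k-g)}\le2\mu^{4g\ell+g}\le2\mu^{r_2}.
\]
So this carving also costs at most $3(\mu+3)\omega(P)$. By Lemma~\ref{lem:narrowcorrect}, the total cost is at most $6(\mu+3)\omega\le24\mu\omega$.

For the running time, we sort the edges with an active endpoint by piece and apply Lemma~\ref{lem:carvetime}. A piece without such edges needs no work, as its dictionaries are empty. Part 2 is one run of Dijkstra's algorithm on the kept edges.
\end{proof}

\subsection{The Initial Layout}

The plain layout of $G$ may have load $\Omega(m)$. We therefore need a better layout to start with.

\begin{lemma}\label{lem:layout}
One can declare some vertices of $G$ \emph{crowded}, label some edges crowded or missed, and construct a layout of all other edges, so that:
\begin{enumerate}[(a)]
\item In expectation, the layout keeps at most $2n$ edges and has load at most $6n/\eps^2$, and at most $2n/p$ edges are missed.
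\item Both endpoints of a crowded edge are crowded, and the expected number of crowded vertices is at most $2n/k^2$.
\item Given the $m^*$ edges with an endpoint in $S_0$, the construction takes $\Oish(m^*+n)$ time. Afterwards, for any edge we can find in $\Oish(1)$ time its label, or its piece and the status of its endpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
If $|S_0|>N$, we label every edge missed. This has probability at most $2^{-N}$, so it adds at most $n^22^{-N}=fnN2^{-N}\le n/p$ to the expected number of missed edges. Otherwise we put $R=S_0$ and proceed as below. The quantities below make sense for every $S_0$, and we bound their unconditional expectations.

\emph{Anchors.} Order the edges by weight, breaking ties in a fixed way. Let $\MSF(X)$ be the minimum spanning forest of $G[X]$ in this order, and let $T=\MSF(S_0)$. The \emph{anchors} of a vertex $v$ are its edges in $\MSF(S_0\cup\{v\})$. We keep all anchors, which include all edges of $T$. The number $\nu(v)$ of anchors of $v$ does not depend on whether $v\in S_0$, and it equals $\deg_T(v)$ when $v\in S_0$. Hence
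\[
p\sum_v\E\,\nu(v)=2\,\E|E(T)|\le2pn .
\]
A vertex is crowded if $\nu(v)>k^2$, and an edge is crowded if both its endpoints are. This gives (b) and the bound on kept edges.

\emph{Pieces.} Let $T_t$ be the forest on $S_0$ formed by the edges of $T$ of class at most $t$. A vertex $v$ \emph{meets} a component $C$ of $T_t$ if $v\in C$, or if $v\notin S_0$ and $v$ has an edge of class at most $t$ into $C$. In the latter case, the first edge from $v$ into $C$ is an anchor of $v$. Otherwise it would be the last edge of a cycle in $G[S_0\cup\{v\}]$, and the other edge of this cycle at $v$ would be an earlier edge into $C$.

Let $uv$ be an edge of class $t$ that is not crowded. If $u$ and $v$ meet a common component of $T_t$, we take the first such component $C$ in a fixed order and put $uv$ in the piece $(t,C)$. The vertices of a piece are the endpoints of its edges. If there is no common component, $uv$ is missed.

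A missed edge $uv$ lies in $\MSF(S_0\cup\{u,v\})$. Otherwise there would be a $u$--$v$ path of earlier edges with nonempty interior in $S_0$, and both $u$ and $v$ would meet the component containing this interior. The event $uv\in\MSF(S_0\cup\{u,v\})$ does not depend on whether $u$ and $v$ lie in $S_0$, so
\[
p^2\sum_{uv\in E}\Pr[uv\in\MSF(S_0\cup\{u,v\})]=\E|E(T)|\le pn .
\]
So this rule misses at most $n/p$ edges in expectation.

\emph{Groups.} Choose a top vertex in each tree of $T$, and let $\mathrm{dep}(x)$ be the weighted distance in $T$ from $x$ to the top of its tree. Choose $\xi$ uniformly from $[0,1)$. For class $t$, \emph{cut} each edge of $T_t$ whose endpoints $x$ have different values of $\lfloor\xi+\mathrm{dep}(x)/(\eps a_t)\rfloor$. An edge $e$ is cut with probability at most $w(e)/(\eps a_t)$. The cuts split each component $C$ into subtrees, which we call \emph{blocks}. The hub of a block is its highest vertex, and it is within distance $\eps a_t$ of every vertex of the block.

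Let $v$ be a vertex of the piece $(t,C)$. If $v\in C$, attach $v$ to its own block. If $v\notin S_0$ and its first edge into $C$ has weight at most $\eps a_t$, attach $v$ to the block that this edge enters. Otherwise $v$ is loose. The vertices attached to the highest block of $C$ form the root, and those attached to any other block form a group. The required routes of length at most $2\eps a_t$ consist of edges of $T$ and at most one more anchor. Hubs are distinct and lie in $S_0$, while loose vertices do not. So this is a layout.

Each group in class $t$ can be charged to the cut edge above its hub. Each loose vertex of a piece of class $t$ can be charged to one of its anchors $e$, of class at most $t$, with $w(e)/(\eps a_t)>1$. Within a class, each cut edge, and each anchor of a given vertex, is charged at most once. For an edge $e$ of class $s$,
\[
\sum_{t\ge s}\frac{w(e)}{\eps a_t}\le\frac{1+\eps}{\eps}\sum_{j\ge0}(1+\eps)^{-j}\le\frac2{\eps^2}.
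\]
Therefore $\E\omega\le(2/\eps^2)\bigl(\sum_v\E\,\nu(v)+\E|E(T)|/p\bigr)\le6n/\eps^2$. This proves (a).

\emph{Running time.} We never list the pieces or the blocks. We compute $T$ by Kruskal's algorithm, and order $S_0$ by the leaves of the tree of merges. Every component that occurs during the algorithm is then an interval. With jump pointers in the tree of merges, we can find the interval containing a given vertex at a given time in $O(\log n)$ time.

For $v\notin S_0$ we go through the edges $vu$ with $u\in S_0$ in order. Such an edge is an anchor exactly when no earlier edge of $v$ enters the component of $u$ at that time, which is one search in a balanced tree. We store the anchors of $v$ by the position of their other endpoint, with range minima. We can then decide in $O(\log n)$ time whether $v$ meets a given component, and find its first edge into that component. An edge that is not crowded has an endpoint that meets at most $k^2$ components of $T_t$. We find its piece by trying all of them.

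The hub of the block of $x$ is the highest ancestor of $x$ that has the same rounded value and is joined to $x$ by edges of class at most $t$. Both conditions are monotone along the path to the top. So jump pointers in $T$ that store the largest class they pass over find the hub in $O(\log n)$ time. The block is the highest in its component exactly when its hub has no parent edge in $T_t$. This proves (c).
\end{proof}

\subsection{The Algorithm and Analysis}

Let $\ell_0=\lceil\log(1/\eps^2)\rceil$. Since $10M\le1/\eps\le20M$ and $M\ge1000$, we have $20\le\ell_0\le M/28$. In Algorithm~\ref{alg:main}, to \emph{vote} means to run Algorithm~\ref{alg:vote} and add its output graph to $H$. Subgraphs are taken without isolated vertices, and each call uses fresh randomness.

\begin{algorithm}[ht]
\caption{Optimal $f$-VFT $(2k-1)$-Spanner, for $\min\{k,L\}\ge1000$}\label{alg:main}
\begin{algorithmic}[1]
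\STATE $H\leftarrow(V,\emptyset)$ and $G'\leftarrow G$
\FOR{$\ell=\ell_0,\ell_0-1,\dots,20$}
\STATE Vote on $G'$ with the narrowing trial for $\ell$; each run builds its own layout by Lemma~\ref{lem:layout} if $\ell=\ell_0$, and uses the plain layout otherwise
\STATE $G'\leftarrow$ the edges with verdict deferred
\STATE \textbf{if} some vertex has edges of more than $4480\ell$ classes in $G'$ \textbf{then return} $G$\label{line:abort}
\ENDFOR
\STATE Vote on each class of $G'$ separately, with the trial of Lemma~\ref{lem:oneclass}\label{line:classes}
\STATE Apply Theorem~\ref{thm:first} to the edges with verdict crowded in round $\ell_0$, and add the result to $H$\label{line:crowded}
\RETURN $H$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:maincorrect}
With probability $1-O(n^{-3})$, Algorithm~\ref{alg:main} does not stop in line~\ref{line:abort} and returns an $f$-VFT $(2k-1)$-spanner.
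\end{lemma}

\begin{proof}
There are $O(n^2)$ votes, so with the stated probability the conclusion of Lemma~\ref{lem:vote} holds for all of them. Suppose that after round $\ell$ a vertex $v$ has an edge of class $t$ in $G'$. Then more than $q/8$ runs deferred an edge of class $t$ at $v$. By Lemma~\ref{lem:narrowcorrect}, each run does so for at most $560\ell$ classes. So there are at most $4480\ell$ such classes, and the algorithm does not stop early. Every edge eventually gets the verdict spanned or missed, possibly inside line~\ref{line:crowded}, and is then protected.
\end{proof}

\begin{lemma}\label{lem:mainsize}
The output of Algorithm~\ref{alg:main} has $O(fn\lambda)$ edges in expectation.
\end{lemma}

\begin{proof}
Stopping early contributes $O(1)$ to the expectation. In round $\ell_0$ the expected load is at most $6\cdot2^{\ell_0}n$, and the layout itself adds $O(n)$ to the cost of the trial. In a later round $\ell$, the test in line~\ref{line:abort} ensures a load of at most $4480(\ell+1)n\le2^\ell n$. By Lemmas~\ref{lem:vote} and~\ref{lem:narrowcost}, the expected number of edges added by the loop is
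\[
O(fn)+\sum_{\ell=20}^{\ell_0}O\bigl(f\cdot\lambda4^{-\ell}\cdot2^\ell n\bigr)=O(fn\lambda).
\]

In line~\ref{line:classes}, let $n_t$ be the number of vertices with an edge of class $t$. Then $\sum_tn_t\le4480\cdot20\,n$. By Lemmas~\ref{lem:vote} and~\ref{lem:oneclass}, this line adds $\sum_tO(f\lambda n_t)=O(fn\lambda)$ edges in expectation.

Unless the first vote fails, each vertex that appears in line~\ref{line:crowded} is crowded in more than $q/8$ runs. By Lemma~\ref{lem:layout}(b), the expected number of such vertices is $O(n/k^2)$. So by Theorem~\ref{thm:first} this line also adds $O(fn\lambda)$ edges in expectation.
\end{proof}

\begin{lemma}\label{lem:maintime}
Algorithm~\ref{alg:main} runs in $\Oish(m)$ time.
\end{lemma}

\begin{proof}
The classes are found by sorting. All trials are fast, by Lemmas~\ref{lem:oneclass}, \ref{lem:narrowcost} and~\ref{lem:layout}(c). So each of the $O(\log k)$ rounds takes $\Oish(m+fn)$ time, as does line~\ref{line:crowded}. Line~\ref{line:classes} takes $\Oish(m+f\sum_tn_t)=\Oish(m+fn)$ time. Finally, $fn\le m$ by~\eqref{eq:normal}.
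\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first arrange that~\eqref{eq:normal} holds. If $k<1000$ we use Theorem~\ref{thm:first}, and otherwise Algorithm~\ref{alg:main}. In either case we obtain, in $\Oish(m)$ time, a subgraph of expected size $O(fn\lambda)=O(f^{1-1/k}n^{1+1/k})$ that is an $f$-VFT $(2k-1)$-spanner with probability $1-O(n^{-3})$. We repeat this $\lceil2\log n\rceil$ times independently and return the smallest output. With high probability all outputs are correct and, by Markov's inequality, one of them has at most twice the expected size.
\end{proof}

\section{Conclusion and Open Questions}

We have shown that vertex fault-tolerant spanners with optimal size and exact stretch can be computed in near-linear time, for all weighted graphs and all $f$ and $k$.

The main remaining question is whether randomness is needed. Our algorithm uses it to choose the colorings, and also to avoid reading all $\Theta(f)$ labels of each edge. Deterministically, optimal size is achievable in polynomial time~\cite{BDR21} and nearly optimal size in $\Oish(fm)$ time~\cite{Par22}, but we know of no $\Oish(m)$ bound even for nearly optimal size. It would also be interesting to remove the logarithmic factors from our running time, and to match our size bound in the distributed and parallel models treated in~\cite{Par22}.

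Our spanners also tolerate $f$ edge faults. When protecting $uv$, each faulty edge other than $uv$ can be replaced by one of its endpoints outside $\{u,v\}$. For edge faults, however, smaller spanners exist in general~\cite{BDR22}, and we do not know how to compute them in near-linear time.

\end{document}
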